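\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\jb}[1]{\langle #1\rangle}
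\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{\sc Second Order Ground State Energy\\ of the Charged Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the term that follows Foldy's law in the high density expansion of the ground state energy of the charged Bose gas.
In the thermodynamic limit with periodic boundary conditions, the energy per particle is $-Ar_s^{-3/4}+B+O(r_s^{\delta})$ Rydberg for some $\delta>0$, where $A$ is Foldy's constant and $B$ is an explicit integral.
The constant $B$, predicted in the 1960s, lies beyond the Bogoliubov approximation.
The proof transfers the explicit diagonalization of a pair interaction Hamiltonian to the $N$-particle space, where it leaves a single cubic remainder.
No information on Bose--Einstein condensation is needed.
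\end{abstract}

\tableofcontents

\section{Introduction}

The charged Bose gas, or bosonic jellium, is a system of equally charged bosons in a uniform neutralizing background.
Foldy \cite{Fo} applied Bogoliubov's approximation to it and found that the energy per particle behaves as $-0.8031\,r_s^{-3/4}$ Rydberg when the Wigner--Seitz radius $r_s$ tends to zero.
The next term has long been believed to be a constant.
This constant cannot be read off from a quadratic Hamiltonian, because it comes from the interaction between the excitations.

A variational calculation with pair states \cite{Gi} gave a correction of order $|\log r_s|$.
Lee and Feenberg \cite{LF}, Brueckner \cite{Br}, and Ma and Woo \cite{MW} then argued that the logarithms cancel and leave a constant of about $0.03$ Rydberg.
On the mathematical side, Foldy's law was proved by Lieb and Solovej \cite{LS} as a lower bound and by Solovej \cite{So} as an upper bound, with a remainder $o(r_s^{-3/4})$.
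The Lee--Huang--Yang formula for the dilute gas \cite{FS} is also a statement on the level of Bogoliubov's approximation.
Higher corrections were obtained in \cite{BPS} for the mean-field limit in a fixed volume.
Related results for fermions can be found in \cite{CHN,BLPS}.
To our knowledge, neither a sharp upper bound nor a sharp lower bound has been proved for the second term of the charged Bose gas.

We consider $N=nL^3$ bosons on the torus $\TT=\RR^3/L\mathbb{Z}^3$ with the Hamiltonian
\begin{equation}\label{H}
 H=-\sum_{i=1}^N\Delta_i+\frac1n\sum_{i<j}v(x_i-x_j),\qquad
 v(x)=\frac1{L^3}\sum_{k\neq0}\frac{e^{ik\cdot x}}{2k^2},
\end{equation}
where $k\in(2\pi/L)\mathbb{Z}^3$, and we put $e(n,L):=L^{-3}\inf\operatorname{spec}H$.
This is the periodic jellium Hamiltonian in Rydberg units, after lengths have been divided by $b:=(r_s^3/12)^{1/4}$ and energies multiplied by $b^2$.
The density becomes $n=(16\pi b)^{-1}$, so that $r_s\to0$ means $n\to\infty$.

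Let $\omega(k):=\sqrt{k^4+1}$ and $\sigma(k):=k^2/\omega(k)$.
With $k_3:=-k_1-k_2$, $\omega_i:=\omega(k_i)$ and $\sigma_i:=\sigma(k_i)$, we define
\begin{align*}
 e_0&:=\frac12\int\Big(\omega(k)-k^2-\frac1{2k^2}\Big)\frac{dk}{(2\pi)^3},\\
 I_1&:=\frac1{24}\iint(k_1^2+k_2^2+k_3^2)(1-\sigma_1)(1-\sigma_2)(1-\sigma_3)\,\frac{dk_1dk_2}{(2\pi)^6},\\
 I_2&:=\frac1{24}\iint\frac{\sigma_1\sigma_2\sigma_3}{\omega_1+\omega_2+\omega_3}
 \Big(\sum_{i<j}k_i\cdot k_j\,(\sigma_i^{-1}-1)(\sigma_j^{-1}-1)\Big)^2\frac{dk_1dk_2}{(2\pi)^6},
\end{align*}
and $e_1:=I_1-I_2$. The integrals converge absolutely.
Our main result, Theorem \ref{main}, says that for some $\delta>0$
\[
 e(n,L)=e_0+\frac{e_1}{n}+O(n^{-1-\delta}),\qquad n\to\infty,
\]
uniformly in $L\ge n^{70}$.
In the original units, the energy per particle in the thermodynamic limit is therefore
\[
 -A\,r_s^{-3/4}+B+O(r_s^{3\delta/4}),\qquad A=-16\pi\,12^{1/4}e_0\approx0.8031,\quad B=256\pi^2e_1 .
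\]
In particular, there is no logarithmic term.
We treat periodic boundary conditions only, and our exponent $\delta$ is small.

The starting point is the explicit diagonalization of pair interaction Hamiltonians by Matsuzawa, Sasaki and Usami \cite{MSU}.
They showed that the one-particle Hamiltonian $S=(T^2+W)^{1/2}$, the operators $X\pm Y=T^{\mp1/2}S^{\pm1/2}$ and the energy $\frac12\tr(S-T)$ describe the diagonalization completely.
Foldy's Hamiltonian has this form, with $T=-\Delta$ and $W=1$.
We do not approximate $H$ by it.
Instead, we use $X+Y$ to define first order differential operators on the $N$-particle space, which play the role of the transformed annihilation operators.
This gives an exact formula for the energy, consisting of Foldy's term, a square and a cubic remainder.
The rest of the paper controls the remainder uniformly in the volume.

Several other ingredients come from earlier work.
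The use of the density as a collective variable, and formal expansions leading to integrals such as $I_1$ and $I_2$, go back to \cite{BZ,LF,DF}.
We compare with Gaussian fields by Stein's method \cite{St}.
We also use Onsager's argument \cite{On}, a symmetrization familiar from commutator estimates for Coulomb gases \cite{Se}, a variant of Barta's inequality \cite{Ba}, and the overlapping windows of \cite{Ro}.

The sections are arranged as follows.
Section \ref{diag} contains the exact formula (Proposition \ref{exact}).
In Section \ref{large}, we bound the energy from below where the fields are large (Proposition \ref{lower}).
In Section \ref{local}, we show that states of low energy are locally Gaussian.
The cubic term is computed in Section \ref{cubic} (Theorem \ref{expansion}), and trial states are constructed in Section \ref{trial} (Proposition \ref{upper}).
The main theorem is proved in Section \ref{gse}.
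Appendix \ref{appA} collects deterministic inequalities, and Appendix \ref{appB} carries the upper bound over to large tori.

\section{Diagonalization of the Quadratic Part}\label{diag}

We begin with notation. Throughout, $n$ is large and $L\ge n^{20}$.
Constants, including those implied by $\lesssim$ and $O(\cdot)$, do not depend on $n$, $L$ or the state.
For $x\in\TT$ we put $d(x)^2:=\sum_{a=1}^3(\frac L\pi\sin\frac{\pi x^a}{L})^2$ and $\jb x:=(1+d(x)^2)^{1/2}$.
For momenta, $\jb k:=(1+k^2)^{1/2}$.

A Fourier multiplier with symbol $\hat a$ and its kernel $L^{-3}\sum_k\hat a(k)e^{ik\cdot x}$ are both denoted by $a$.
The term $k=0$ is omitted if $\hat a$ is singular there.
We say that $a$ has order $m$ if $|\partial^\alpha\hat a|\le C_\alpha\jb k^{m-|\alpha|}$, with constants independent of $n$, $L$ and all cutoff parameters.
Let $P_R$ have the symbol $\hat P_1(k/R)$, where $\hat P_1$ is smooth, radial, between $0$ and $1$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$.
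Let $\Pi_0$ have the symbol $k\otimes k/k^2$.

Put $\tau:=n^{-200}$, $T:=-\Delta$ and $W:=e^{-\tau T}$, and let $H_\tau$ be \eqref{H} with $v$ replaced by $v_\tau:=Wv$.
If $p_t$ is the heat kernel, then $v-v_\tau=\frac12\int_0^\tau(p_t-L^{-3})\,dt$.
Since $p_t\ge0$ and $\norm{p_t}_{3/2}\lesssim t^{-1/2}$, Sobolev's inequality gives
\begin{equation}\label{reg}
 -n\tau L^3\le H-H_\tau\le C\tau^{1/2}L^3\sum_i(1-\Delta_i).
\end{equation}
Following \cite{MSU}, we set
\[
 S:=(T^2+W)^{1/2},\qquad w:=\tfrac12(S-T)=\tfrac12W(S+T)^{-1},\qquad u:=T^{-1}w .
\]
Then $S$ is elliptic of order $2$ and $w$ has order $-2$.
The symbol bounds for $w$ hold with an additional factor $e^{-\tau k^2/2}$.
On functions of mean zero we have
\begin{equation}\label{alg}
 \tfrac12v_\tau=w+Tu^2,\qquad 1+2u=ST^{-1}.
\end{equation}
From now on $\sigma$ denotes the symbol of $TS^{-1}$.
For $|k|\le n$, it agrees with the function in the introduction up to a factor $1+O(n^{-190})$.
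Note that $2\hat u\sigma=1-\sigma$.

We associate with a configuration $(x_1,\dots,x_N)$ the fields
\[
 \rho:=\frac1n\sum_i\delta_{x_i},\qquad \xi:=\sqrt n(\rho-1),\qquad \phi:=\nabla u\,\xi,\qquad \gamma:=2\phi+\nabla\xi .
\]
By \eqref{alg}, they satisfy
\begin{equation}\label{rel}
 \dv\phi=-w\xi,\qquad \xi=-S^{-1}\dv\gamma,\qquad \phi=wS^{-1}\gamma .
\end{equation}
For a functional $F$ of $\xi$, let $\bD_xF:=\nabla_x\,\delta F/\delta\xi(x)$, so that $\sqrt n\,\nabla_iF=\bD_{x_i}F$.
For a vector field $\bff(x)$ depending on $\xi$, let $\partial\bff(x):=\bD_z\cdot\bff(x)|_{z=x}$.
For example, $\partial\phi=w_0:=-\Delta u(0)=w(0)-\frac12L^{-3}$.

By a \emph{state} we mean a normalized non-negative $\Psi\in H^1(\TT^N)$ which is symmetric and translation invariant.
Averaging $|\Psi|^2$ over permutations and translations does not increase the energy.
Hence the infimum of the energy over states equals its infimum over all normalized functions, symmetric or not.

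We write $\EE$ and $\PP$ for the expectation and the probability with respect to $\Psi^2$, and $\Eb[f]:=L^{-3}\EE\int f$.
If $f$ is translation covariant, then $\Eb[f]=\EE\int gf$ for every deterministic $g$ with $\int g=1$.
Put $\bs(x_i):=-\sqrt n\,\nabla_i\Psi/\Psi$.
This vector is defined only at the particles and will always be multiplied by $\rho$.
The kinetic energy per volume is $\Eb[\rho|\bs|^2]$.
Finally, $\cE(\Psi):=L^{-3}\langle\Psi,H_\tau\Psi\rangle$.

\begin{lem}\label{ibp}
Let $\bff$ be smooth in $x$ and in the positions of the particles. Then
\begin{equation}\label{ibp1}
 2\,\EE\int\rho\,\bff\cdot\bs=\EE\int(\xi\dv\bff+\rho\,\partial\bff),
\end{equation}
or equivalently,
\begin{equation}\label{ibp2}
 \EE\int\bff\cdot\gamma=\EE\int\rho\,\partial\bff-2\,\EE\int\bff\cdot(\rho\bs-\phi).
\end{equation}
\end{lem}

\begin{proof}
We have $\sum_i\nabla_i\cdot[n^{-1/2}\bff(x_i)]=\int(\xi\dv\bff+\rho\,\partial\bff)$.
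Multiply by $\Psi^2$ and integrate by parts.
\end{proof}

\begin{prop}\label{exact}
Let $e_{0,L}:=\frac12L^{-3}\tr(S-T-v_\tau)$, where the trace is taken over functions of mean zero. Then $e_{0,L}=e_0+O(n^{-3})$, and every state satisfies
\begin{equation}\label{exact1}
 \cE(\Psi)=e_{0,L}+\Eb[\rho|\bs-\phi|^2]-n^{-1/2}\,\Eb[|\phi|^2\xi].
\end{equation}
\end{prop}

\begin{proof}
By \eqref{alg}, $e_{0,L}=-L^{-3}\sum_{k\ne0}\hat w^2/k^2$.
The momenta $|k|>n$ contribute $O(n^{-3})$, and replacing the sum by an integral costs $O(L^{-1})$.
This proves the first claim.
Again by \eqref{alg}, the potential energy per volume is
\[
 \tfrac12\Eb[\xi\,v_\tau\xi]-\tfrac12v_\tau(0)=\Eb[\xi\,w\xi]-w_0+\Eb[|\phi|^2]+e_{0,L}.
\]
Equation \eqref{ibp1} with $\bff=\phi$ gives $\Eb[\xi\,w\xi]-w_0=-2\Eb[\rho\,\phi\cdot\bs]$.
Adding the kinetic energy and completing the square, we get \eqref{exact1}.
\end{proof}

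\begin{rem}
In the notation of \cite{MSU}, $1+2u=(X+Y)^2$ and $TS^{-1}=(X-Y)^2$.
The square in \eqref{exact1} is $L^{-3}\sum_i\norm{(\nabla_i+n^{-1/2}\phi(x_i))\Psi}^2$.
It takes the place of the second quantization of $S$.
\end{rem}

\section{A Lower Bound for Large Fields}\label{large}

The last term of \eqref{exact1} is not small where the density is far from $1$.
In this section, we modify the square in such regions.

Fix an even $\varphi\in C_c^\infty$, supported in the unit ball, with $\varphi\ge0$ and $\int\varphi=1$.
Put $\varphi_y:=\varphi(\cdot-y)$.
For a constant $M\ge1$, let $\zeta$ be the multiple of $(1+d(x)^2/M^2)^{-6}$ with $\int\zeta=1$.
Then $\zeta*\zeta\lesssim\zeta$ and
\begin{equation}\label{temp}
 |\partial^\alpha\zeta|\le C_\alpha M^{-1}\zeta\quad(\alpha\ne0),\qquad \zeta(x)\le C\jb{x-y}^{12}\zeta(y),
\end{equation}
where $C_\alpha$ and $C$ do not depend on $M$.
The bounds \eqref{temp} are inherited by $\zeta*f$ for every $f\ge0$.
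We measure the local size of the fields by
\begin{gather*}
 Q:=\zeta*|\phi|^2,\qquad \Xi(y):=\norm{\varphi_y\xi}_{H^{-2}}^2,\qquad Z:=Q+\zeta*\Xi,\\
 \varpi:=(Z/n)^{1/16}+(Z/n)^{1/2}.
\end{gather*}
Their basic properties are given in Lemma \ref{fields}.

For $p\ge2$, let $\vartheta_p$ be a smooth non-decreasing function equal to $t^p$ on $[0,1/2]$ and to $1$ on $[1,\infty)$.
Thus $t\vartheta_p'\lesssim\vartheta_p\lesssim t^p$. We define
\[
 \theta:=\vartheta_{24}(Q/\sqrt n),\qquad \eta:=\zeta*\theta,\qquad \chi:=1-\eta,\qquad \beta:=\bs-\chi\phi,
\]
and
\[
 \cF:=\Eb[\rho|\beta|^2]-n^{-1/2}\,\Eb[\chi^2|\phi|^2\xi].
\]

\begin{prop}\label{lower}
If $M$ is large enough, there is $c>0$ such that every state satisfies
\[
 \cE(\Psi)\ge e_0+\cF+c\,\Eb[\theta Z]-Cn^{-2}.
\]
\end{prop}

\begin{proof}
Inserting $\bs=\beta+\chi\phi$ in \eqref{exact1}, we get
\[
 \cE(\Psi)=e_{0,L}+\cF+\Eb[(1-\chi^2)|\phi|^2]-2\Eb[\rho\,\eta\,\phi\cdot\bs].
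\]
Since $1-\chi^2\ge\eta$, equation \eqref{ibp1} with $\bff=\eta\phi$ shows that $\cE(\Psi)-e_{0,L}-\cF\ge L^{-3}\EE J$, where
\[
 J:=\int\eta|\phi|^2+\int\eta\,\xi\,w\xi-\int\xi\,\nabla\eta\cdot\phi-w(0)\int\eta\rho-\int\rho\,\phi\cdot\bD\eta
\]
and $\bD\eta(x):=\bD_x\eta(x)$.
We estimate $J$ for a fixed configuration. Put $h:=\sqrt\eta$ and $f:=h\xi$.

\textbf{Step 1.} With $C$ independent of $M$,
\begin{equation}\label{step1}
 \int\eta\,\xi\,w\xi-\int\xi\,\nabla\eta\cdot\phi\ge\int f\,wf-\frac CM\big(\norm f_{H^{-2}}^2+\norm{h\phi}_2^2\big).
\end{equation}
Indeed, let $u_1:=(1-P_1)u$.
After symmetrization in $x$ and $y$, the difference between the left-hand side and $\int f\,wf$ is
\begin{align*}
 \iint\frac{(h(x)-h(y))^2w(x-y)-(\nabla\eta(x)-\nabla\eta(y))\cdot\nabla u_1(x-y)}{2h(x)h(y)}f(x)f(y)&\\
 -\int f\,\frac{\nabla\eta}{\eta}\cdot hP_1\phi&.
\end{align*}
By \eqref{temp} and Lemma \ref{mult} (2), the kernel in the first term maps $H^{-2}$ to $H^2$ with norm $O(M^{-1})$.
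Moreover, $\norm{\eta^{-1}\nabla\eta\cdot hP_1\phi}_{H^2}\le CM^{-1}\norm{h\phi}_2$.
This proves \eqref{step1}.

\textbf{Step 2.} We claim that
\begin{equation}\label{step2}
 \int f\,wf-w(0)\int\eta\rho\ge\frac18\norm f_{H^{-2}}^2-Cn^{1/3}\int\eta\rho-C\tau^{1/4}\int\eta(n+Q).
\end{equation}
Write $w=\frac14\int_0^\infty e^{-t}p_{t+\tau}\,dt+w'$.
From $k^2\le\hat S\le k^2+1$ we obtain $\frac18\hat W\jb k^{-4}\le\hat w'\lesssim\jb k^{-4}$.
Hence $w'(0)\lesssim1$ and
\[
 \int f\,w'f\ge\tfrac18\norm f_{H^{-2}}^2-\tau^{1/4}\norm f_{H^{-7/4}}^2 .
\]
The kernel of $(1-\Delta)^{-7/4}$ is bounded and decays exponentially.
Thus Lemma \ref{fields} (1) gives $\norm f_{H^{-7/4}}^2\lesssim\int\eta(n+Q)$.

Next consider $\int f\,p_{t+\tau}f-p_{t+\tau}(0)\int\eta\rho$.
Since $p_{t+\tau}$ is positive definite, this is at least $-C(1+t^{-3/2})\int\eta\rho$.
Since $p_{t+\tau}\ge0$ and $f=\sqrt n(h\rho-h)$, it is also at least $-2n\int h\rho\,p_{t+\tau}h$, and hence at least $-Cn\int\eta\rho$ for $t\le1$.
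We use the first bound for $t>n^{-2/3}$ and the second one otherwise.
This gives \eqref{step2}.

\textbf{Step 3.} Since $\norm{\nabla^2u}_2\lesssim1$, the Schwarz inequality gives
\begin{equation}\label{DQ}
 |\bD_xQ(y)|\lesssim Q(y)^{1/2}.
\end{equation}
Hence $|\bD\eta|\lesssim\zeta*(\theta Q^{-1/2}1_{Q\le\sqrt n})$.
By Lemma \ref{fields} (1), we have $\zeta*\rho\lesssim1+Q/n$ and $\zeta*(\rho|\phi|)\lesssim\sqrt n(1+Q/n)$.
Therefore the last term of $J$ and the two error terms in \eqref{step2} are bounded by
\[
 C\int\theta\big(n^{1/2}Q^{-1/2}+n^{1/3}+n^{-2/3}Q\big)\lesssim n^{-1/24}\int\theta Q+n^{-2}L^3 .
\]
Here we have treated the sets $\{Q\ge n^{3/8}\}$ and $\{Q<n^{3/8}\}$ separately.
Finally, $\norm{h\phi}_2^2=\int\theta Q$ and $\norm f_{H^{-2}}^2\gtrsim\int\eta\,\Xi=\int\theta\,\zeta*\Xi$.
Taking $M$ large in \eqref{step1}, we conclude that $J\ge c\int\theta Z-Cn^{-2}L^3$.
\end{proof}

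We fix $M$ so that Proposition \ref{lower} and the inequality \eqref{garding} below hold.

\section{Local Gaussian Approximation}\label{local}

In this section, $\Psi$ is an arbitrary state, and errors are measured by
\[
 \cD:=1+n\,\Eb[\rho|\beta|^2]+n\,\Eb[\theta Z].
\]
We use three parameters
\[
 K:=n^{\epsilon},\qquad\Lambda:=n^{\lambda},\qquad\Lambda':=n^{\lambda'},\qquad 0<\epsilon\ll\lambda\ll\lambda'\ll1 .
\]
In expressions such as $K^C$ or $\Lambda^C$, the exponent does not depend on $\epsilon,\lambda,\lambda'$.
We fix first $\lambda'$, then $\lambda$ and then $\epsilon$, so that
\[
 \Lambda'^{\,C}\le n^{1/1000},\qquad \Lambda^C\le\Lambda'^{\,1/4},\qquad K^C\le\Lambda^{1/4}
\]
for the finitely many exponents that occur.
Multiplicative constants may depend on these choices.
We put $\delta:=\lambda/4$ and $\mu:=3/2+\epsilon$.
When $Q$, $Z$ or $\varpi$ appears without an argument outside an integral over $\TT$ or an average $\Eb$, it is evaluated at the origin.

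Let $j_*:=\lceil\epsilon^{-1}\log_2n\rceil$, and define
\[
 A_0:=P_1\phi,\qquad A_j:=2^{-3j/2}(P_{2^j}-P_{2^{j-1}})\xi\quad(j\ge1),\qquad Y_j:=\int\zeta^4|A_j|^2 .
\]
Take a smooth $\chi_*:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[
 \psi:=\chi_*(Q/K)\prod_{j=0}^{j_*}\chi_*(Y_j/K).
\]
The same cutoff centered at $y$ is denoted by $\psi_y$.

\begin{lem}\label{tail}
The following statements hold.
\begin{itemize}
\item[(1)] $\EE[(1+Z)1_{\psi\ne1}]\lesssim K\cD/n$ and $\EE\sup_x|\bD_x\psi|\lesssim\cD/n$.
\item[(2)] On the support of $\psi$, we have $\int\varphi_z\rho\lesssim\jb z^6$ and
$\norm{\varphi_z\phi}_{H^\mu}+\norm{\varphi_z\xi}_{H^{-\mu}}\lesssim K^C\jb z^{24}$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\psi_*:=\chi_*(Q/\sqrt n)$ and $\theta_j:=\vartheta_p(Y_j/\sqrt K)$, where $p=p(\epsilon)$ is so large that $K^{-p/4}\le4^{-j_*}/n$.
We estimate
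\[
 a_j:=\EE[\psi_*^2\theta_jY_j]\quad(0\le j\le j_*),\qquad z_*:=\EE[Z1_{Z>K}].
\]

\textbf{Step 1.} With $m_j:=\min\{2^{-j},n^{-1/160}\}$, we have
\begin{equation}\label{aj}
 a_j\lesssim4^{-j}\cD/n+m_j^2z_* .
\end{equation}
By \eqref{rel}, $A_j=\mathsf a_j\gamma$, where the symbol of $\mathsf a_j$ has size $2^{-5j/2}$, is supported in $|k|\le2^{j+1}$, and is smooth on the scale $2^j$.
Let $\bff_j:=\mathsf a_j^*(\zeta^4A_j)$. Then $\int\bff_j\cdot\gamma=Y_j$.
The Schwarz inequality and Lemma \ref{mult} (1) give
\begin{gather}
 |\bff_j(z)|\lesssim2^{-j}\zeta(z)^2Y_j^{1/2},\qquad \norm{\varphi_z\bff_j}_{H^2}\lesssim\zeta(z)^2Y_j^{1/2},\notag\\
 |\partial\bff_j|\lesssim\zeta^4,\qquad |\bD_xY_j|\lesssim2^jY_j^{1/2}.\label{DY}
\end{gather}
On the support of $\psi_*$, Lemma \ref{fields} shows that $\int\varphi_z\rho\lesssim\jb z^6$ and $\varpi(z)\lesssim n^{-1/160}\jb z^6$.
We apply \eqref{ibp2} to $\psi_*^2\theta_j\bff_j$. The left-hand side is $a_j$.

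Consider the first term on the right-hand side.
The contributions of $\partial\bff_j$ and $\bD\theta_j$ are $O(\EE[\psi_*^2\theta_j])$.
The derivative of $\psi_*$ is bounded by \eqref{DQ}, and it vanishes unless $Q\ge\sqrt n$, an event of probability at most $\cD/n$.
Hence it contributes $O(2^{-j}a_j^{1/2}(\cD/n)^{1/2})$.

In the second term, we write $\rho\bs-\phi=(\rho-1)\phi+\rho(\beta-\eta\phi)$.
By Lemma \ref{fields} (4) and $\Eb[\eta Z]\lesssim\Eb[\theta Z]$,
\[
 \EE\,\psi_*^2\int\zeta\rho\,|\beta-\eta\phi|^2\lesssim\cD/n .
\]
Thus the part $\rho(\beta-\eta\phi)$ also contributes $O(2^{-j}a_j^{1/2}(\cD/n)^{1/2})$.
Using either the $H^2$ bound on $\bff_j$ with Lemma \ref{fields} (3), or the pointwise bound with Lemma \ref{fields} (4), we get
$|\int\bff_j\cdot\phi\,(\rho-1)|\lesssim m_jY_j^{1/2}Z^{1/2}$ on the support of $\psi_*$.
Altogether, by the Schwarz inequality,
\[
 a_j\lesssim\EE[\psi_*^2\theta_j]+4^{-j}\cD/n+m_j^2\,\EE[\psi_*^2\theta_jZ].
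\]
The last expectation is at most $K\EE[\psi_*^2\theta_j]+z_*$, and $m_j^2K\le1$.
Finally, $\EE[\psi_*^2\theta_j]\lesssim K^{-1/4}a_j+K^{-p/4}$.
This proves \eqref{aj}.

\textbf{Step 2.} Let $Z'(y):=\norm{\varphi_y\phi}_2^2+\Xi(y)$, so that $Z'\lesssim Z\lesssim\zeta*Z'$.
If $Q>\sqrt n$, then $Z'(0)\lesssim\theta(0)Z$.
If $Q\le\sqrt n$, we decompose the fields dyadically.
Since $\norm{\varphi_z\xi}_{H^{-7/4}}^2\lesssim n+Q(z)$, the frequencies above $2^{j_*}$ contribute $O(1)$, and
\[
 Z'(0)\lesssim1+\sum_{j\le j_*}2^{-j/2}Y_j\lesssim\sqrt K+\sum_{j\le j_*}2^{-j/2}\theta_jY_j .
\]
By Jensen's inequality and translation invariance,
\[
 z_*\lesssim\EE(Z'(0)-C\sqrt K)_+\lesssim\cD/n+\sum_j2^{-j/2}a_j .
\]
Together with \eqref{aj}, this gives $z_*\lesssim\cD/n$ and $a_j\lesssim4^{-j}\cD/n$.
In particular, $\PP(Q>K)\lesssim\cD/n$ and $\PP(Q\le2K,\ Y_j>K)\lesssim4^{-j}\cD/n$.
Now (1) follows from \eqref{DQ} and \eqref{DY}.

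\textbf{Step 3.} On the support of $\psi$, we have $\norm{\varphi_zA_j}_2\lesssim K^{1/2}\jb z^{24}$ for $j\le j_*$.
For $j>j_*$, Lemma \ref{fields} (1) gives $\norm{\varphi_zA_j}_2\lesssim\sqrt n\jb z^6$.
The $j$-th dyadic piece of $\xi$ in $H^{-\mu}$ carries a factor $2^{-\epsilon j}$, and that of $\phi$ in $H^\mu$ carries a factor $2^{\epsilon j}e^{-c\tau4^j}$.
Since $2^{\epsilon j_*}\ge n$ and $\tau^{-\epsilon}=K^{200}$, summation over $j$ proves (2).
\end{proof}

\begin{lem}\label{locibp}
Let $\bff$ be as in Lemma \ref{ibp}. Suppose that $\norm{\varphi_z\bff}_{H^\mu}\le\Theta\jb z^{-60}$ on the support of $\psi$, with a deterministic $\Theta$. Then
\begin{align}
 \EE\,\psi\int\bff\cdot\gamma&=\EE\,\psi\int\rho\,\partial\bff-\frac2{\sqrt n}\,\EE\,\psi\int\xi\,\bff\cdot\phi-2\,\EE\,\psi\int\rho\,\bff\cdot\beta+O(K^C\Theta\cD/n)\label{fine}\\
 &=\EE\,\psi\int\rho\,\partial\bff+O(K^C\Theta\cD/\sqrt n).\label{rough}
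\end{align}
\end{lem}

\begin{proof}
Apply \eqref{ibp2} to $\psi\bff$, and use $\rho\bs-\phi=n^{-1/2}\xi\phi+\rho\beta-\rho\eta\phi$.
The terms containing $\bD\psi$ and $\eta$ are $O(K^C\Theta\cD/n)$, by Lemma \ref{tail} and $\Eb[\eta]=\Eb[\theta]\lesssim\cD/n$.
This is \eqref{fine}.
Since $H^\mu$ is an algebra, $|\int\xi\,\bff\cdot\phi|\lesssim K^C\Theta$ on the support of $\psi$.
The term with $\beta$ is $O(\Theta(\cD/n)^{1/2})$ by the Schwarz inequality.
As $\cD\ge1$, we get \eqref{rough}.
\end{proof}

We call a finite sum of expressions
\[
 \int F(z_1,\dots,z_m)\cdot\gamma(z_1)\otimes\dots\otimes\gamma(z_m)\,dz_1\cdots dz_m,\qquad m\le4,
\]
a \emph{regular polynomial} if the tensors $F$ are deterministic and each seminorm $\sup\prod_a\jb{z_a}^l|\partial^\alpha F|$ is $O(\Lambda'^{\,C})$, with $C=C(l,\alpha)$.
By \eqref{rel}, such polynomials may equally be written in terms of $\xi$ and $\phi$.
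Let $\EE_0$ be the expectation under which $\xi$ is the centered Gaussian field on $\TT$ with covariance $TS^{-1}$.

\begin{lem}\label{gauss}
Every regular polynomial $\mathsf P$ satisfies
\[
 \EE[\psi\mathsf P]=\EE_0[\mathsf P]+O(n^{-1/4}\cD).
\]
If $\mathsf P$ is homogeneous of degree one, then $\EE[\psi\mathsf P]=O(n^{-3/4}\cD)$.
\end{lem}

\begin{proof}
Degree zero is covered by Lemma \ref{tail} (1).
In degree one, $\EE\mathsf P=0$ by translation invariance and $|\mathsf P|\lesssim\Lambda'^{\,C}Z^{1/2}$.
Hence Lemma \ref{tail} (1) gives the second claim.

In degree $m\ge2$, write $\mathsf P=\int\bff\cdot\gamma$ by singling out the variable $z_1$.
Then $\Theta\lesssim\Lambda'^{\,C}$ in Lemma \ref{locibp}.
The operator $\bD_x$ removes one factor $\gamma(z_a)$, applies $\Pi_0S$ to $F$ in the variable $z_a$ and evaluates the result at $z_a=x$.
This preserves smoothness, and the decay in the other variables.
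Thus $\int\partial\bff$ is a regular polynomial of degree $m-2$, and $\int(\rho-1)\partial\bff=O(n^{-1/2}\Lambda'^{\,C})$ on the support of $\psi$.
By \eqref{rough},
\[
 \EE[\psi\mathsf P]=\EE\Big[\psi\int\partial\bff\Big]+O(n^{-1/4}\cD).
\]
Since $\gamma=\nabla ST^{-1}\xi$, Gaussian integration by parts gives $\EE_0[\mathsf P]=\EE_0\int\partial\bff$.
The lemma follows by induction.
\end{proof}

\section{Expansion of the Cubic Term}\label{cubic}

Let $\nu$ be the kernel of $P_1$, and let $\nu_y:=\nu(\cdot-y)$. We put
\[
 \phi_t:=e^{-tS}P_\Lambda\phi,\qquad\xi_t:=e^{-tS}P_{5\Lambda}\xi,\qquad \Pi:=P_{1/\Lambda}+(1-P_{1/\Lambda})\Pi_0,
\]
and define the vector fields
\begin{gather*}
 \bg_y:=\int_0^\infty e^{-tS}\Big[\nabla(\nu_y|\phi_t|^2)+2\,\Pi wP_\Lambda(\nu_y\phi_t\xi_t)\Big]dt,\\
 \bg:=\int\bg_y\,dy,\qquad\bG:=\int\psi_y\,\bg_y\,dy .
\end{gather*}
All multipliers here have smooth symbols, all frequencies are $O(\Lambda)$, and $S\ge c>0$.
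Hence $\bg_0(x)$ is a regular quadratic polynomial whose kernel is also smooth and rapidly decreasing in $x$, and
\begin{equation}\label{gy}
 |\partial_x^\alpha\bg_y(x)|\lesssim\Lambda^{C(\alpha)}\jb{x-y}^{-100}(1+Q(y)).
\end{equation}

\begin{thm}\label{expansion}
Every state satisfies
\begin{gather}
 \Eb[\rho|\bG|^2]=I_2+O(n^{-\delta}\cD),\label{G2}\\
 \cF=\frac{e_1}n+\Eb\big[\rho|\beta+n^{-1/2}\bG|^2\big]+O(n^{-1-\delta}\cD).\label{F}
\end{gather}
\end{thm}

We first compute the Gaussian expectations that will be needed.

\begin{lem}\label{wick}
We have
\begin{align*}
 \EE_0\big[\xi\,\partial\bg-2\xi\,\bg\cdot P_{\Lambda'}\phi\big](0)&=-I_1+O(\Lambda^{-1}),\\
 \EE_0|\bg(0)|^2&=I_2+O(\Lambda^{-1}).
\end{align*}
\end{lem}

\begin{proof}
Write $\xi=\sum_{k\ne0}\xi_ke^{ik\cdot x}$, so that $\EE_0|\xi_k|^2=L^{-3}\sigma(k)$.
Let $k_3:=-k_1-k_2$ and $\pi_i:=\hat P_\Lambda(k_i)$, and put
\[
 \Omega:=\sum_{i=1}^3\hat S(k_i),\qquad\mathsf b:=\sum_{i<j}k_i\cdot k_j\,\hat u_i\hat u_j\,\pi_i\pi_j .
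\]
Then $\bg=\sum\bmm(k_1,k_2)\xi_{k_1}\xi_{k_2}e^{-ik_3\cdot x}$ with the symmetric symbol $\bmm=ik_3\mathsf b/\Omega+\bmm^\perp$, where
\[
 \bmm^\perp=\frac{i\,\hat P_{1/\Lambda}(k_3)\hat w_3}{\Omega}\Big(1-\frac{k_3\otimes k_3}{k_3^2}\Big)(k_1\hat u_1\pi_1+k_2\hat u_2\pi_2).
\]
The symbol vanishes for $k_3=0$, so $\EE_0\bg=0$.
We use Wick's theorem, the identity $1-2\hat u\sigma=\sigma$, and symmetrization in the momenta.
The first expectation is
\begin{align*}
 \frac2{L^6}\sum\bmm\cdot(-ik_1)(1-2\hat u_1\sigma_1)\sigma_2
 &=\frac1{L^6}\sum\bmm\cdot(ik_3)\,\sigma_1\sigma_2
 =-\frac1{3L^6}\sum\mathsf b\,\sigma_1\sigma_2\sigma_3\\
 &=\frac1{4L^6}\sum k_1\cdot k_2\,\pi_1\pi_2\prod_{i=1}^3(1-\sigma_i).
\end{align*}
In the last step we have dropped a sum that is odd in $k_1$.
Since $1-\sigma\lesssim\jb k^{-4}$, removing $\pi_1\pi_2$ costs $O(\Lambda^{-1})$.
The identity $\sum_{i<j}k_i\cdot k_j=-\frac12\sum_ik_i^2$ then gives $-I_1$.

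The second expectation is
\[
 \frac2{L^6}\sum|\bmm|^2\sigma_1\sigma_2=\frac2{3L^6}\sum\frac{\mathsf b^2\sigma_1\sigma_2\sigma_3}{\Omega}+\frac2{L^6}\sum|\bmm^\perp|^2\sigma_1\sigma_2 .
\]
Since $k^2\hat u^2\sigma\lesssim\jb k^{-6}$, the last term and the effect of the factors $\pi_i$ are $O(\Lambda^{-3})$.
In both computations the summands are bounded, and piecewise smooth with derivatives bounded by $n^2$ on the set where all $|k_i|\ge1/n$.
As $L\ge n^{20}$, the sums can be replaced by integrals within the stated errors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion}]
We have $\Eb[\chi^2|\phi|^2\xi]=\EE\int\nu\chi^2|\phi|^2\xi$.
In Steps 1--3, an error is called negligible if it is $O(n^{-1/2-\delta}\cD)$.

\textbf{Step 1.} Up to a negligible error, $\EE\int\nu\chi^2|\phi|^2\xi$ equals $\EE\,\psi\int\nu|\phi|^2\xi$.

If $\theta(z)\ne1$, then $Q(y)\lesssim\sqrt n\jb{y-z}^{12}$ for all $y$.
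Hence $\chi=\zeta*(1-\theta)\lesssim(\sqrt n/Q)^{3/4}$.
We distinguish the cases $Q\le n^{3/4}$ and $Q>n^{3/4}$, and obtain from Lemma \ref{fields} (2) that $\chi^2\varpi\lesssim n^{-1/320}$ everywhere.
Since $\chi$ satisfies \eqref{temp}, Lemma \ref{fields} (3) gives
\[
 \Big|\int\nu\chi^2|\phi|^2\xi\Big|\lesssim n^{1/2-1/320}Z .
\]
By Lemma \ref{tail} (1), inserting $\psi$ causes a negligible error.
On the support of $\psi$, we have $|\int\nu(1-\chi^2)|\phi|^2\xi|\lesssim K^C\eta(0)$, and $\EE\eta(0)\lesssim\cD/n$.
This completes Step 1.

\textbf{Step 2.} Up to a negligible error, $\phi$ can then be replaced by $P_\Lambda\phi$.

Put $\Phi:=(1+P_\Lambda)\phi$, $w_1:=(1+P_\Lambda)w$ and $a:=(1-P_\Lambda)wS^{-1}$. By \eqref{rel},
\[
 \int\nu(|\phi|^2-|P_\Lambda\phi|^2)\xi=\int\bff\cdot\gamma,\qquad\bff:=a(\nu\Phi\xi).
\]
The multiplier $\Lambda^{1/2}a$ has order $-7/2\le-2\mu$, and $H^\mu$ multiplies $H^{-\mu}$.
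Thus \eqref{rough} applies with $\Theta=K^C\Lambda^{-1/2}$, and its error is negligible.
It remains to estimate $\EE\,\psi\int\rho\,\partial\bff$.

Since $\nabla a(0)=0$, we have
\[
 \partial\bff=a(0)\dv(\nu\Phi)+\big(a\cdot(w_1-L^{-3})\big)*(\nu\xi),
\]
where the dot denotes the pointwise product of kernels.
The term with $L^{-3}$ is clearly negligible.
Moreover, $\int\partial\bff$ is a bounded multiple of $\int\nu\xi$, so its contribution is negligible by Lemma \ref{gauss}.
What is left is $n^{-1/2}$ times
\[
 a(0)\,\EE\,\psi\int\xi\,\nabla\nu\cdot\Phi+\EE\,\psi\int\nu\xi\,(\mathsf k*\xi),\qquad\mathsf k:=(a-a(0))\cdot w_1 .
\]
The first term is $O(K^C/\Lambda)$, because $|a(0)|\lesssim1/\Lambda$.

For the second term, we observe that $\mathsf k(0)=0$ and
\[
 \hat{\mathsf k}(k)=L^{-3}\sum_q\hat a(q)\big(\hat w_1(k-q)-\hat w_1(k)\big),\qquad|\hat a(q)|\lesssim|q|^{-4}1_{|q|\ge\Lambda}.
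\]
For $|q|<|k|/2$ we expand to second order in $q$. The linear term cancels, since $\hat a$ is even.
For $|q|\ge|k|/2$ we estimate the two terms separately. This gives
\[
 |\partial^\alpha\hat{\mathsf k}(k)|\lesssim(\Lambda+|k|)^{-1}\jb k^{-2}\lesssim\Lambda^{-1/2}\jb k^{-5/2}
\]
for every $\alpha$.
By \eqref{rel}, $\int\nu\xi\,(\mathsf k*\xi)=\int\bff'\cdot\gamma$ with $\bff':=\nabla S^{-1}\mathsf k(\nu\xi)$.
For this field we can again take $\Theta=K^C\Lambda^{-1/2}$, and
\[
 \partial\bff'=\nu\,L^{-3}\sum_k\sigma\hat{\mathsf k}=\nu\,L^{-3}\sum_k(\sigma-1)\hat{\mathsf k}=O(\Lambda^{-1/2})\,\nu .
\]
Hence \eqref{rough} bounds the second term by $K^C\Lambda^{-1/2}\cD$.
This completes Step 2.

\textbf{Step 3.} Up to a negligible error,
\begin{equation}\label{step3}
 \EE\,\psi\int\nu|P_\Lambda\phi|^2\xi=-n^{-1/2}I_1-2\,\Eb[\rho\,\bG\cdot\beta].
\end{equation}
Indeed, $\Pi\gamma=\gamma$ because $\gamma$ is a gradient. Thus \eqref{rel} gives
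\begin{align*}
 \int\bg_0\cdot\gamma&=\int_0^\infty\!\!\int\nu\big(|\phi_t|^2S\xi_t+2\xi_t\,\phi_t\cdot S\phi_t\big)\,dx\,dt\\
 &=-\int_0^\infty\frac d{dt}\int\nu|\phi_t|^2\xi_t\,dx\,dt=\int\nu|P_\Lambda\phi|^2\xi .
\end{align*}
We apply \eqref{fine} to $\bg_0$, with $\Theta=\Lambda^C$.
By translation invariance, $\EE\,\psi\int\rho\,\bg_0\cdot\beta=\Eb[\rho\,\bG\cdot\beta]$.
The polynomial $\int\partial\bg_0$ is homogeneous of degree one, so it is negligible by Lemma \ref{gauss}.
The remaining terms are
\[
 n^{-1/2}\,\EE\,\psi\int(\xi\,\partial\bg_0-2\xi\,\bg_0\cdot\phi).
\]
With $u':=(1-P_{\Lambda'})u$, symmetrization gives
\[
 \int\xi\,\bg_0\cdot(1-P_{\Lambda'})\phi=\frac12\iint(\bg_0(x)-\bg_0(y))\cdot\nabla u'(x-y)\,\xi(x)\xi(y).
\]
The multiplier $\Lambda'^{\,1/2}\nabla u'$ has order $-5/2$.
We use Lemma \ref{mult} (2) with $b=(\bg_0(x)-\bg_0(y))\jb x^{30}\jb y^{30}$, together with \eqref{gy} and the bound $\norm{\jb\cdot^{-30}\xi}_{H^{-\mu}}\lesssim K^C$.
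It follows that the double integral is $O(\Lambda^C\Lambda'^{\,-1/2})$ on the support of $\psi$.
Thus $\phi$ can be replaced by $P_{\Lambda'}\phi$.
The resulting polynomial is regular, and \eqref{step3} follows from Lemmas \ref{gauss} and \ref{wick}.

\textbf{Step 4.} We have $\Eb[\rho|\bG|^2]=\EE\,\psi\int\rho\,\bg_0\cdot\bG$.
By \eqref{gy} and $\EE(1-\psi_y)\lesssim K\cD/n$, replacing $\bG$ by $\bg$ on the right-hand side costs $O(\Lambda^C\cD/n)$.
Replacing $\rho$ by $1$ costs $O(\Lambda^Cn^{-1/2})$.
Since $\int\bg_0\cdot\bg$ is a regular polynomial, \eqref{G2} follows from Lemmas \ref{gauss} and \ref{wick}.

By Steps 1--3,
\[
 \cF=\Eb[\rho|\beta|^2]+2n^{-1/2}\Eb[\rho\,\bG\cdot\beta]+I_1/n+O(n^{-1-\delta}\cD).
\]
Completing the square and using \eqref{G2}, we obtain \eqref{F}.
\end{proof}

\section{Construction of Trial States}\label{trial}

In this section, we construct states of nearly minimal energy on tori whose size is a power of $n$.
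As before, $\xi_k$ denotes the Fourier coefficients of $\xi$.

\begin{prop}\label{upper}
Suppose that $n^{20}\le L\le3n^{20}$ and that $N$ is the cube of an integer.
Then there is a state $\Psi$ with $\Eb[\rho|\bs|^2]\lesssim n$ such that
\begin{gather}
 L^{-3}\langle\Psi,H\Psi\rangle\le e_0+e_1/n+Cn^{-1-\delta},\label{up1}\\
 \sum_{k\ne0}\frac{\EE|\xi_k|^2}{k^2\jb k^2}\lesssim n,\qquad\sum_{0<|k|\le n^5/L}\frac{\EE|\xi_k|^2}{k^2}\lesssim n^{-3/2}.\label{up2}
\end{gather}
\end{prop}

We define
\[
 \cU_3:=\int_0^\infty\!\!\int|(1-P_{1/\Lambda})\phi_t|^2\xi_t\,dx\,dt,\qquad\cU:=\frac12\int\xi\,u\xi-n^{-1/2}\cU_3,
\]
and $\bg'(x):=\bD_x\cU_3$. Then $\bD\cU=\phi-n^{-1/2}\bg'$.
The field $\bg'$ is the gradient of a regular quadratic polynomial with frequencies $O(\Lambda)$, and both are bounded by $\Lambda^C(1+Q)$.
The symbol of $\bg'$ is $ik_3\mathsf b'/\Omega$, where $\mathsf b'$ is $\mathsf b$ with $\pi_i$ replaced by $\pi_i(1-\hat P_{1/\Lambda}(k_i))$.
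As in the proof of Lemma \ref{wick}, it follows that
\begin{equation}\label{gg}
 \EE_0|\bg(0)-\bg'(0)|^2\lesssim\Lambda^{-3}.
\end{equation}
Let $\cL:=\sum_i(\Delta_i-2\nabla_i\cU\cdot\nabla_i)$, which is symmetric with respect to the weight $e^{-2\cU}$.
We also put
\[
 \tilde\zeta:=(1+d(x)^2/M^2)^{-3/2},\qquad\tilde Q:=\tilde\zeta*|\phi|^2,\qquad\cX:=\int(\tilde Q/K)^p\,dy .
\]
Note that $\int\tilde\zeta\lesssim\log n$.

\begin{lem}\label{barrier}
If $p=p(\epsilon)$ is large enough, then the set $\{\cX<1\}$ is non-empty. On this set, $\sup Q\lesssim K$ and
\[
 \cL\cX\le n^{-10}(1-\cX).
\]
\end{lem}

\begin{proof}
Suppose that the particles form a cubic lattice of spacing $n^{-1/3}$.
Then Parseval's identity shows that the mean of $|\phi|^2$ over a lattice cell is $O(1/n)$. Hence $\cX<1$.

Now let $\cX<1$.
Since $|\nabla\tilde Q|\lesssim\tilde Q$, we have $Q\lesssim\tilde Q\lesssim K$ everywhere.
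By Lemma \ref{fields}, the $\rho$-measure of each unit ball is $O(1)$, and $\varpi\lesssim n^{-1/100}$.
A direct computation gives
\[
 \cL\phi=-S\phi-2w\Pi_0\mathbf r,\qquad\mathbf r:=(\rho-1)\phi-n^{-1/2}\rho\,\bg' .
\]
We consider $\tilde Q$ at the origin and put $\bh:=w\Pi_0(\tilde\zeta\phi)$.
Then $\bD\tilde Q=2\bh$ and
\[
 \cL\tilde Q=-2\int\tilde\zeta\,\phi\cdot S\phi-4\int\bh\cdot\mathbf r+2\int\rho\,\big(\tilde\zeta*|\nabla^2u|^2\big).
\]
The last term is $O(\log n)$.
For the first term, we apply Lemma \ref{mult} (2) with $b=(\tilde\zeta(x)/\tilde\zeta(y))^{1/2}-1$ and use the ellipticity of $S$.
If $M$ is large, this gives
\begin{equation}\label{garding}
 \int\tilde\zeta\,\phi\cdot S\phi\ge c\int\tilde\zeta\,(|\phi|^2+|\nabla\phi|^2).
\end{equation}

For the second term, note that $(1-P_1)w\Pi_0$ has order $-2$.
A dyadic decomposition shows that the kernel of $P_1w\Pi_0$ and its derivatives are $O(\jb x^{-3})$.
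Hence $\norm{\varphi_z\bh}_{H^2}\lesssim K^{1/2}(\log n)\tilde\zeta(z)$.
By Lemma \ref{fields} (3) and (2),
\[
 \Big|\int\bh\cdot\mathbf r\Big|\lesssim1+n^{-1/200}\int\tilde\zeta\,(1+Z)\lesssim1+n^{-1/200}\int\tilde\zeta\,(|\phi|^2+|\nabla\phi|^2).
\]
Therefore $\cL\tilde Q\le-c\tilde Q+C\log n$.

Moreover, $\sum_i|\nabla_i\tilde Q|^2=4\int\rho|\bh|^2\lesssim\norm\bh_{H^2}^2\lesssim\tilde Q$.
It follows that $\cL\tilde Q^p\le-c\tilde Q^p+C(\log n)^p$, and the same holds at every point of $\TT$. Hence
\[
 \cL\cX\le-c\cX+CL^3(K^{-1}\log n)^p .
\]
For large $p$, the last term is at most $n^{-10}$. Since $n^{-10}\le c$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $F:=(1-\cX)_+$, and let $\Psi$ be the normalized multiple of $Fe^{-\cU}$. Then
\[
 \bs=\phi-n^{-1/2}\bg'+\beta',\qquad\beta'(x_i):=-\sqrt n\,\nabla_iF/F .
\]
By Lemma \ref{barrier},
\[
 \int|\nabla F|^2e^{-2\cU}=\int F\,(\cL\cX)\,e^{-2\cU}\le n^{-10}\int F^2e^{-2\cU}.
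\]
Thus $\Eb[\rho|\beta'|^2]\le n^{-10}$.

On the support of $\Psi$, we have everywhere $Q\lesssim K$, $|\phi|\lesssim\sqrt n$, $Z\lesssim n$ and $\theta,\eta\le n^{-10}$.
Consequently the kinetic energy per volume is $O(n)$, and \eqref{exact1} gives $\cE(\Psi)=e_0+\cF+O(n^{-2})$.
We also have
\[
 \Eb\big[\rho|\beta+n^{-1/2}\bg'|^2\big]\lesssim n^{-9},\qquad\cD\lesssim1+\Eb[\rho|\bg'|^2]\lesssim\Lambda^C .
\]

The fields $\bg$ and $\bg'$ have frequencies $O(\Lambda)$ and are bounded by $\Lambda^C$.
Hence, in $\Eb[\rho|\bg'|^2]$ and $\Eb[\rho|\bg-\bg'|^2]$, we can replace $\rho$ by $\psi$ at a cost $O(\Lambda^Cn^{-1/2})$.
Lemma \ref{gauss}, Lemma \ref{wick} and \eqref{gg} now give $\cD\lesssim1$ and $\Eb[\rho|\bg-\bg'|^2]\lesssim\Lambda^{-3}$.
By \eqref{gy} and Lemma \ref{tail} (1), $\Eb[\rho|\bG-\bg|^2]\lesssim\Lambda^C/n$.
Therefore the square in \eqref{F} is $O(n^{-1}\Lambda^{-3})$, and \eqref{up1} follows from Theorem \ref{expansion} and \eqref{reg}.

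We turn to \eqref{up2}. On the support of $\Psi$,
\begin{equation}\label{energy}
 \sum_{k\ne0}\frac{|\xi_k|^2}{k^2\jb k^2}\lesssim L^{-3}\int Z\lesssim n,
\end{equation}
which gives the first bound.
Let $\kappa:=n^5/L$, and let $f_<$ be the part of $f$ with frequencies $0<|k|\le\kappa$.
The second sum in \eqref{up2} is comparable to $\Eb[|\phi_<|^2]$.
We apply \eqref{ibp2} to $\bff=wS^{-1}\phi_<$, for which $\partial\bff$ is a constant of size $O(\kappa^3)$. This gives
\[
 \Eb[|\phi_<|^2]\lesssim\kappa^3+\Eb\big[|(\rho\bs-\phi)_<|^2\big],
\]
where
\[
 \rho\bs-\phi=n^{-1/2}\xi\phi-n^{-1/2}\bg'-n^{-1}\xi\bg'+\rho\beta' .
\]
The second term contributes $O(\kappa^2\Lambda^C)$, because $\bg'$ is the gradient of a function bounded by $\Lambda^C$.
Since $f_<=(P_1f)_<$, the third term contributes $O(n^{-2}\Lambda^C)$ and the fourth term $O(n^{-10})$.

For the first term, let $k,k'\ne0$ and $q:=k+k'$ with $|q|\le1$.
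From the identity $|k/k^2+k'/k'^2|=|q|/(|k||k'|)$ we obtain
\[
 |k\hat u(k)+k'\hat u(k')|\lesssim\frac{|q|}{|k|\jb k\,|k'|\jb{k'}} .
\]
By symmetrization and \eqref{energy}, the Fourier coefficient of $\xi\phi$ at $q$ is $O(|q|n)$.
Hence the first term contributes at most $C(\kappa L)^3\kappa^2n\lesssim n^{-14}$.
This proves \eqref{up2}.
\end{proof}

\section{Ground State Energy}\label{gse}

We can now prove the main result.

\begin{thm}\label{main}
There are constants $\delta>0$, $C$ and $n_0$ such that
\[
 \Big|e(n,L)-e_0-\frac{e_1}{n}\Big|\le Cn^{-1-\delta}
\]
for all $n\ge n_0$ and all $L\ge n^{70}$ with $nL^3\in\mathbb{N}$.
The lower bound holds for all $L\ge n^{20}$.
\end{thm}

\begin{proof}
Let $\Psi$ be any state, and put
\[
 \mathcal R:=n\,\Eb\big[\rho|\beta+n^{-1/2}\bG|^2\big]+n\,\Eb[\theta Z].
\]
By \eqref{G2}, $\cD\le1+2\mathcal R+2I_2+Cn^{-\delta}\cD$.
Since $\cD$ is finite, we get $\cD\lesssim1+\mathcal R$.
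Proposition \ref{lower} and \eqref{F} then give
\[
 n(\cE(\Psi)-e_0)\ge e_1+c\,\mathcal R-Cn^{-\delta}(1+\mathcal R)\ge e_1-Cn^{-\delta}.
\]
Together with \eqref{reg}, this proves the lower bound.

For the upper bound, choose an integer $m$ with $\ell:=L/m\in[n^{20},2n^{20}]$.
Let $N_0$ be the largest cube not exceeding $n\ell^3$, and put $n':=N_0/\ell^3=n(1-O(n^{-20}))$.
We apply Proposition \ref{upper} with $(n',\ell)$ in place of $(n,L)$.
By the lower bound just proved, the potential energy per volume of the resulting state is $O(n)$.
Hence changing the coupling constant from $1/n'$ to $1/n$ changes the energy per volume by $O(n^{-19})$.

Lemma \ref{glue} now provides a function of $m^3N_0$ particles on $\TT$ with energy per volume at most $e_0+e_1/n+Cn^{-1-\delta}$.
We put the remaining $N-m^3N_0$ particles in the constant function.
They add no energy, since $\int v=0$.
The resulting function is admissible, because symmetry does not affect the infimum.
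\end{proof}

\appendix

\section{Inequalities on Multipliers and Local Fields}\label{appA}

We use two standard facts from the symbol calculus \cite[Section 18.1]{Ho}.
The first follows by integration by parts in $k$.
The second follows from the Taylor expansion of $b$ at the diagonal, since multiplying a kernel by $x^\alpha$ lowers its order by $|\alpha|$.
Both pass to the torus by periodization, uniformly in $L$.

\begin{lem}\label{mult}
Let $s\in\RR$.
\begin{itemize}
\item[(1)] If $|\partial^\alpha\hat a|\le C_\alpha\jb k^m$ for all $\alpha$, then
\[
 \norm{\varphi_y\,af}_{H^{s-m}}\lesssim\int\jb{y-z}^{-100}\norm{\varphi_zf}_{H^s}\,dz .
\]
\item[(2)] Let $a$ have order $m$. Suppose that $b(x,y)$ vanishes to order $j$ on the diagonal and satisfies $|\partial^\alpha b|\le C_\alpha\jb{x-y}^{30}$ for all $\alpha$.
Then $b(x,y)a(x-y)$ is the kernel of a bounded operator from $H^s$ to $H^{s-m+j}$.
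\end{itemize}
The bounds depend on only finitely many of the constants in the hypotheses.
\end{lem}

The next lemma holds for every configuration. Its proof relies on the positivity of $\rho$.

\begin{lem}\label{fields}
Let $\mathcal B$ be a ball of fixed radius centered at $y$, and let $Q$, $Z$ and $\varpi$ be evaluated at $y$.
\begin{itemize}
\item[(1)] $\rho(\mathcal B)\lesssim1+(Q/n)^{1/2}$ and $\sup_{\mathcal B}|\phi|\lesssim(n+Q)^{1/2}$.
\item[(2)] $Z\lesssim Q+n^{4/5}(1+Q)^{1/5}$ and $Z\lesssim1+\zeta*(|\phi|^2+|\nabla\phi|^2)(y)$.
\item[(3)] If $\bff$ and $f$ are supported in $\mathcal B$, then
\[
 \Big|\int\bff\cdot\phi\,(\rho-1)\Big|\lesssim\norm\bff_{H^2}Z^{1/2}\varpi,\qquad\Big|\int f|\phi|^2(\rho-1)\Big|\lesssim\norm f_{C^2}Z\varpi .
\]
\item[(4)] $\int_{\mathcal B}\rho|\phi|^j\lesssim Z^{j/2}(1+\varpi)$ for $j=1,2$.
\end{itemize}
\end{lem}

\begin{proof}
Take a non-negative Schwartz function $g\ge1_{\mathcal B}$ whose Fourier transform has compact support.
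By \eqref{rel}, $\int g\xi=\int\phi\cdot\nabla w^{-1}g=O(Q^{1/2})$.
This gives the first bound in (1).

For $0<r\le1$, let $k_r$ be the periodization of $(1+|x|^2/r^2)^{-50}$, and write
\[
 \phi=\phi'+\phi'',\qquad\phi':=P_{1/r}\phi .
\]
The dyadic piece of $\nabla u$ at frequency $R\ge1$ is an odd kernel bounded by $C\min\{R|x|,(R|x|)^{-100}\}$.
Summing over the dyadic $R\ge1/r$, we get
\begin{equation}\label{high}
 |\phi''|\lesssim\sqrt n\,k_r*(\rho+1).
\end{equation}
For $r=1$, this gives the second bound in (1).

By (1), $\norm{\varphi_y\xi}_{H^{-7/4}}^2\lesssim n+Q$.
For $1\le R\le n^2$, the multiplier $P_Rw^{-1}$ has order $2$.
We split $\xi=-P_Rw^{-1}\dv\phi+(1-P_R)\xi$ and use Lemma \ref{mult} (1). This yields
\[
 Z\lesssim\min\big\{R^2Q,\ \zeta*(|\phi|^2+|\nabla\phi|^2)(y)\big\}+R^{-1/2}(n+Q).
\]
The choices $R=\max\{1,(n/(1+Q))^{2/5}\}$ and $R=n^2$ prove (2).

To prove (3), put $\varepsilon:=(Z/n)^{1/2}$. If $\varepsilon>1$, then (3) follows from (1).
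Let $\varepsilon\le1$ and $r:=\varepsilon^{1/2}$. All norms below are taken on a fixed neighborhood of $\mathcal B$.
We have $\norm{\rho-1}_{H^{-2}}\lesssim\varepsilon$ and $\norm\phi_{H^1}\lesssim Z^{1/2}$, and hence
\[
 \norm{\phi'}_{H^2}\lesssim r^{-1}Z^{1/2},\qquad\norm{\phi'}_\infty\lesssim r^{-1/2}Z^{1/2}.
\]
Therefore
\begin{align*}
 \Big|\int\bff\cdot\phi'(\rho-1)\Big|&\lesssim\norm\bff_{H^2}Z^{1/2}\varepsilon^{1/2},\\
 \Big|\int f|\phi'|^2(\rho-1)\Big|&\lesssim\norm f_{C^2}Z\varepsilon^{1/4}.
\end{align*}
In particular, $\int_{\mathcal B}(\rho+1)|\phi'|^2\lesssim Z$.

Next, let $g_r:=k_r*(\rho+1)$. Then
\[
 \norm{g_r}_\infty\lesssim r^3+r^{-1/2}\varepsilon\lesssim\varepsilon^{3/4},\qquad\norm{g_r}_2\lesssim r^3+r\varepsilon\lesssim\varepsilon^{3/2}.
\]
Since $k_r(x-x')\lesssim r^{-3}\int_{|z-x|\le r}k_r(x-z)k_r(z-x')\,dz$, we also have
\[
 \int_{\mathcal B}(\rho+1)g_r\lesssim r^{-3}\norm{g_r}_2^2\lesssim\varepsilon^{3/2}.
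\]
By \eqref{high},
\[
 \int_{\mathcal B}(\rho+1)|\phi''|\lesssim Z^{1/2}\varepsilon^{1/2},\qquad\int_{\mathcal B}(\rho+1)|\phi''|^2\lesssim Z\varepsilon^{1/4}.
\]
The term with $\phi'\cdot\phi''$ is $O(Z\varepsilon^{1/8})$ by the Schwarz inequality.
As $\varepsilon^{1/8}\le\varpi$, this proves (3).
Finally, (4) follows from (3) on a larger ball, from (1), and from the Schwarz inequality.
\end{proof}

\section{On the Passage to Large Tori}\label{appB}

\begin{lem}\label{glue}
Let $\Psi$ be a state of $N_0=n\ell^3$ particles on the torus of side $\ell\in[n^{20},3n^{20}]$, satisfying \eqref{up2} with $\ell$ in place of $L$.
Let $L=m\ell\ge n^{70}$ with an integer $m$.
Then there is a normalized function of $m^3N_0$ particles on the torus of side $L$ whose kinetic and potential energies per volume each exceed those of $\Psi$ by at most $Cn^{-3/2}$.
\end{lem}

\begin{proof}
Put $d_0:=\ell n^{-3}$.
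Choose a smooth $h_1\ge0$ supported in $[-d_0,\ell+d_0]$ with
\[
 \sum_{j\in\mathbb{Z}}h_1(t+j\ell)^2=1,\qquad|h_1^{(i)}|\lesssim d_0^{-i},
\]
and let $h(x):=h_1(x^1)h_1(x^2)h_1(x^3)$.
We extend $\Psi$ periodically.
The function $\Psi\prod_ih(x_i)$ is normalized, and its kinetic energy exceeds that of $\Psi$ by $N_0\ell^{-3}\int|\nabla h|^2\lesssim N_0/(\ell d_0)$.
We take the tensor product of its $m^3$ translates by the vectors of $\ell\mathbb{Z}^3$.
The claim on the kinetic energy follows.

The one-particle density of the product is exactly $n$.
Let $n^2+g(x-y)$ be the two-particle density of $\Psi$, so that
\[
 g\ge-n^2,\qquad g(z)=n\sum_k(\EE|\xi_k|^2-\ell^{-3})e^{ik\cdot z}.
\]
Let $\Gamma(z):=\ell^{-3}\int h(x)^2h(x-z)^2dx$, and denote by $v_L$ and $v_\ell$ the potentials on the two tori.
The potential energies per volume of the product and of $\Psi$ are $\frac1{2n}\int\Gamma v_Lg$ and $\frac1{2n}\int v_\ell\,g$, respectively.
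On the support of $\Gamma$ we have $v_L(z)=(8\pi|z|)^{-1}+O(1/L)$, and the error contributes $O(n\ell^3/L)=O(n^{-9})$.

We split $(8\pi|z|)^{-1}=v'+v''$, where $\hat v''=e^{-k^2}/(2k^2)$, and split $v_\ell$ accordingly.
The function $v'$ is non-negative and rapidly decreasing.
Removing the zero mode of its periodization changes the energy by $O(\ell^{-3})$.
Since $0\le1-\Gamma(z)\lesssim(d_0+|z|)/\ell$,
\[
 \frac1n\int(\Gamma-1)v'g\le n\int(1-\Gamma)v'\lesssim n^{-2}.
\]

For $v''$, the difference of the two energies is
\begin{equation}\label{diff}
 \frac12\sum_k(\EE|\xi_k|^2-\ell^{-3})\big(\mathsf v(k)-\hat v''(k)1_{k\ne0}\big),\qquad\mathsf v:=(2\pi)^{-3}\hat\Gamma*\hat v''\ge0 .
\end{equation}
Here $(2\pi)^{-3}\int\hat\Gamma=\Gamma(0)=1-O(n^{-3})$ and
\[
 0\le\hat\Gamma(q)\lesssim\prod_{a=1}^3\ell\,\jb{\ell q^a}^{-2}\jb{d_0q^a}^{-200}.
\]
In particular, $\int|q|\hat\Gamma(q)\,dq\lesssim\ell^{-1}\log n$.

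For $|k|>n^5/\ell$, we split the convolution at $|q|=|k|/2$ and obtain
\[
 |\mathsf v(k)-\hat v''(k)|\lesssim n^{-3}|k|^{-2}\jb k^{-4}.
\]
By the first bound in \eqref{up2}, these momenta contribute $O(n^{-2})$ to \eqref{diff}.

For every $k\ne0$, we have $\mathsf v(k)\lesssim|k|^{-2}$.
This is clear for the part of the convolution with $|k-q|\ge|k|/2$.
In the other part, one coordinate of $q$, say $q^1$, satisfies $|q^1|\gtrsim|k|$.
Integrating over $q^1$, we bound this part by
\[
 \frac C{\ell k^2}\iint\frac{\ell^2\jb{\ell q^2}^{-2}\jb{\ell q^3}^{-2}}{|(k^2-q^2,\,k^3-q^3)|}\,dq^2dq^3\lesssim|k|^{-2},
\]
where the superscripts inside the integral denote coordinates.
By the second bound in \eqref{up2}, the momenta $0<|k|\le n^5/\ell$ contribute at most $Cn^{-3/2}+Cn^5/\ell$ to \eqref{diff}.
The term $k=0$ is non-positive, since $\xi_0=0$.
This proves the lemma.
\end{proof}

{\small
\begin{thebibliography}{00}

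\bibitem{Ba} J. Barta, Sur la vibration fondamentale d'une membrane, \textit{C. R. Acad. Sci. Paris}, \textbf{204}, 472--473, (1937)

\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta and B. Schlein, Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit, arXiv:2610.25262

\bibitem{BZ} N. N. Bogoliubov and D. N. Zubarev, The wave function of the lowest state of a system of interacting Bose particles, \textit{Sov. Phys. JETP}, \textbf{1}, 83, (1955)

\bibitem{BPS} L. Bo{\ss}mann, S. Petrat and R. Seiringer, Asymptotic expansion of low-energy excitations for weakly interacting bosons, \textit{Forum Math. Sigma}, \textbf{9}, e28, (2021)

\bibitem{Br} K. A. Brueckner, Charged boson gas at high density, \textit{Phys. Rev.}, \textbf{156}, 204, (1967)

\bibitem{CHN} M. R. Christiansen, C. Hainzl and P. T. Nam, The correlation energy of the electron gas in the mean-field regime, arXiv:2405.01386

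\bibitem{DF} T. B. Davison and E. Feenberg, Variance of $H$ in the Bijl--Dingle--Jastrow description of liquid He$^4$, \textit{Phys. Rev.}, \textbf{178}, 306, (1969)

\bibitem{Fo} L. L. Foldy, Charged boson gas, \textit{Phys. Rev.}, \textbf{124}, 649--651, (1961); erratum, \textbf{125}, 2208, (1962)

\bibitem{FS} S. Fournais and J. P. Solovej, The energy of dilute Bose gases, \textit{Ann. of Math.}, \textbf{192}, 893--976, (2020)

\bibitem{Gi} M. Girardeau, Ground state of the charged Bose gas, \textit{Phys. Rev.}, \textbf{127}, 1809, (1962)

\bibitem{Ho} L. H\"ormander, \textit{The Analysis of Linear Partial Differential Operators III}, Springer, (1985)

\bibitem{LF} D. K. Lee and E. Feenberg, Ground state and low excited states of a boson liquid with applications to the charged boson system, \textit{Phys. Rev.}, \textbf{137}, A731, (1965)

\bibitem{LS} E. H. Lieb and J. P. Solovej, Ground state energy of the one-component charged Bose gas, \textit{Comm. Math. Phys.}, \textbf{217}, 127--163, (2001); erratum, \textbf{225}, 219--221, (2002)

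\bibitem{MW} S.-K. Ma and C.-W. Woo, Theory of a charged Bose gas. I, \textit{Phys. Rev.}, \textbf{159}, 165, (1967)

\bibitem{MSU} Y. Matsuzawa, I. Sasaki and K. Usami, Explicit diagonalization of pair interaction models, arXiv preprint, (2019)

\bibitem{On} L. Onsager, Electrostatic interaction of molecules, \textit{J. Phys. Chem.}, \textbf{43}, 189--196, (1939)

\bibitem{Ro} D. W. Robinson, \textit{The Thermodynamic Pressure in Quantum Statistical Mechanics}, Lecture Notes in Physics 9, Springer, (1971)

\bibitem{Se} S. Serfaty, Mean field limit for Coulomb-type flows, \textit{Duke Math. J.}, \textbf{169}, 2887--2935, (2020)

\bibitem{So} J. P. Solovej, Upper bounds to the ground state energies of the one- and two-component charged Bose gases, \textit{Comm. Math. Phys.}, \textbf{266}, 797--818, (2006)

\bibitem{St} C. Stein, A bound for the error in the normal approximation to the distribution of a sum of dependent random variables, \textit{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, Vol.~II, 583--602, (1972)

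\end{thebibliography}
}
\end{document}
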